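\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}

\title{Removable singularities for minimal submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The theorem of Remmert and Stein extends a complex subvariety across any
subvariety of lower dimension. We prove the analogous statement for minimal
submanifolds of every dimension and codimension: closed sets of Hausdorff
codimension two are removable. Nothing is assumed near the singular set, and
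finite volume is part of the conclusion. In fact, for an $n$-dimensional
stationary varifold, the singular set may have any dimension below
$n-2+\epsilon$, where $\epsilon>0$ depends only on $n$. Such sets can have
positive capacity and are then not removable for bounded harmonic functions.

The proof cuts out the singular set along a level set of a subharmonic
function, with a level that changes from point to point. It also applies to
bounded mean curvature and to Riemannian manifolds. We do not reach the
expected optimal exponent $n-1$.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Bers showed in 1951 that a solution of the minimal surface equation cannot have
an isolated singularity, \cite{Be}. By later work of Nitsche, De
Giorgi--Stampacchia and Simon, a solution in $n$ variables extends across any
closed set $A$ with $\cH^{n-1}(A)=0$, whatever its behavior near $A$,
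\cite{Ni,DS,Si1}. There is a parallel theory for complex subvarieties, which are
also minimal. Remmert and Stein extended them across subvarieties of lower
dimension, \cite{RS}. Shiffman showed that $\cH^{n-1}(A)=0$ is again enough,
where $n$ is the real dimension, \cite{Sh}.

Graphs and complex subvarieties are both calibrated, and their special structure
controls the volume near $A$. Harvey and Lawson took up the extension problem
for general minimal varieties in 1975, \cite{HL1}; see also \cite{G} for
isolated singularities of surfaces. When the variety is only stationary, their
theorem needs a bound on the $(n-2)$-dimensional size of $A$.

The difficulty is the volume. If balls of radius $r$ centered on $A$ contain
volume at most $C\,r^n$, then a standard cutoff removes any closed set with
$\cH^{n-1}(A)=0$. However, that bound comes from monotonicity, and monotonicity
is only available after $A$ has been removed. A priori, the volume near $A$ need
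not even be finite.

\subsection{Codimension two}

An $n$-varifold in an open set $O\subset\RR^N$ is a Radon measure $V$ on the
pairs $(x,P)$, where $x\in O$ and $P$ is an $n$-plane, \cite{Al,Si2}. Its volume
$\|V\|$ is the projection of $V$ to $O$. We say that $V$ has mean curvature at
most $\Lambda$ if
\begin{align}	\label{e:H}
	\int \dv_P X \, dV \leq \Lambda \int |X| \, d\|V\|
\end{align}
for every smooth vector field $X$ with compact support in $O$, and that $V$ is
stationary if this holds with $\Lambda=0$. Every properly immersed minimal
submanifold gives a stationary varifold. We always take $n\geq 2$. Neither
rectifiability nor a lower density bound will be needed. A varifold in
$O\setminus A$ is extended to $O$ by giving $A$ no volume.

Our first result is the Remmert--Stein theorem for minimal submanifolds.

\begin{Thm}	\label{t:two}
If $A$ is closed in $O\subset\RR^N$ and has Hausdorff dimension at most $n-2$,
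then every stationary $n$-varifold in $O\setminus A$ has locally finite volume
in $O$ and is stationary in $O$.
\end{Thm}

The set $A$ need not be compact or rectifiable, and $\cH^{n-2}$ need not be
$\sigma$-finite on it. Thus the hypothesis is exactly the conclusion of
Almgren's theorem on the singular set of an area-minimizing current, \cite{Am}.

\subsection{Sets of positive capacity}

The exponent $n-2$ is where potential theory stops. The function $-|x|^{2-n}$ is
subharmonic on every $n$-plane when $n\geq 3$. Its translates can be added up to
a function that is $-\infty$ on $A$ precisely when $A$ has zero capacity for this
kernel; cf. \cite{HL2}. This fails for every closed set of dimension greater
than $n-2$, and for some sets of dimension $n-2$; see \cite{Ma}. A compact subset
of $\RR^n$ with positive capacity is not removable for bounded harmonic
functions.

The next theorem shows that capacity is not an obstruction for minimal
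submanifolds. It contains Theorem \ref{t:two}.

\begin{Thm}	\label{t:main}
There exists $\epsilon\in(0,1)$, depending only on $n$, so that the following
holds. Suppose that $A$ is closed in $O\subset\RR^N$ and
\begin{align}	\label{e:small}
	\cH^{n-2+\epsilon}(A)=0 \, .
\end{align}
If $V$ is an $n$-varifold in $O\setminus A$ with mean curvature at most
$\Lambda$, then:
\begin{enumerate}
\item For each compact $Q\subset O$, there are a compact
$Q'\subset O\setminus A$ and a constant $C'$, both independent of $V$, with
$\|V\|(Q\setminus A)\leq C'\,\|V\|(Q')$.
\item The extension of $V$ has mean curvature at most $\Lambda$ in $O$.
\end{enumerate}
\end{Thm}

We know of no earlier result for stationary varifolds of arbitrary dimension and
codimension that removes general sets of positive capacity without a volume
bound. Since $\epsilon$ does not depend on $N$, the theorem passes to manifolds:

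\begin{Cor}	\label{c:riem}
Suppose that $A$ is a closed subset of a smooth Riemannian manifold and satisfies
\eqref{e:small}. Every stationary $n$-varifold in the complement of $A$ has
locally finite volume near $A$ and is stationary across $A$.
\end{Cor}

For smooth submanifolds, we get the following:

\begin{Cor}	\label{c:smooth}
Suppose that $A$ is closed in $O\subset\RR^N$ and satisfies \eqref{e:small}, and
that $\Sigma^n$ is a minimal submanifold properly immersed in $O\setminus A$.
Then $r^{-n}\,\Vol(B_r(x)\cap\Sigma)$ is finite and nondecreasing in
$r<\dist(x,\partial O)$ for every $x\in O$. If $\Sigma$ is oriented, then it is a
locally integral current without boundary in $O$.
\end{Cor}

\subsection{Cutting off without a volume bound}

Suppose that $w$ is subharmonic on $n$-planes. If $\nabla w$ is cut off by an
increasing function of $w$, then the derivative of the cutoff contributes a term
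of the right sign, and no volume bound is needed to discard it. This is how
Colding and Minicozzi prove volume doubling in a slab, \cite[Section 1]{CM}; cf.
White's work on area blow-up, \cite{W}. To use it here, one needs a level set of
$w$ that encloses $A$ tightly. A potential of small mass has no such level set
when $A$ has positive capacity.

We let the level vary. Section \ref{s:pot} builds a potential with a well around
each point of $A$. The wells are shallow, but each one is deep on its own scale
when compared with the slope produced by all larger scales. We cut at a
different level in each well and turn the vector field until it is normal to the
cut. The error from turning is paid for by making $w$ strictly subharmonic. This
in turn makes the wells shallower, and the main point is that the two effects
can be balanced.

\subsection{Sharpness}

Neither conclusion of Theorem \ref{t:main} holds for all sets with locally finite
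$\cH^{n-1}$ measure. A half-plane is stationary off its boundary, but not across
it. For the volume, take disjoint flat $n$-disks of radius $2^{-j}$ and
multiplicity $2^{nj}$ that converge to a point. Let $A$ consist of this point and
the boundary spheres. Then $A$ is compact with $\cH^{n-1}(A)<\infty$, and the
disks are stationary off $A$ with infinite total volume.

The results for graphs and complex subvarieties suggest that
$\cH^{n-1}(A)=0$ is the optimal condition in general. We do not prove this. Our
$\epsilon$ is small, and the argument gives nothing for dimensions near $n-1$.

\subsection{Organization}

Section \ref{s:pot} constructs the potential. Section \ref{s:cut} uses it to
build vector fields that vanish near the singular set. Varifolds play no role in
these two sections. Section \ref{s:ext} proves Theorem \ref{t:main} for
$n\geq 3$. Section \ref{s:last} deals with surfaces and the two corollaries.

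\section{A potential for the singular set}	\label{s:pot}

We will assume that $n\geq 3$ until Section \ref{s:last}. Let $B$ be the closed
unit ball in $\RR^N$, let $B_r(x)$ denote open balls, and set $r_k=2^{-k}$. Given
an $n$-plane $P$, write $\nabla^P$ for the projection of the gradient to $P$ and
set $\Delta_P=\dv_P\nabla$. Matrices are measured in the operator norm. The
positive constants $c$ and $C$ may change from line to line, but they depend
only on $n$.

The construction uses a large integer $L$, which will be fixed in terms of $n$ in
Section \ref{s:cut}. It is important that $c$ and $C$ do not depend on $L$. Set
\begin{align}	\label{e:M}
	M=2^{nL} \quad\text{and}\quad \epsilon=\frac{1}{28\,M} \, .
\end{align}

\subsection{The Green's function one scale at a time}

If $R^2=r^2+|x|^2$ and $p>0$, then
\begin{align}	\label{e:R}
	-\Delta_P R^{-p} &= p\,n\,R^{-p-2}-p\,(p+2)\,|Px|^2\,R^{-p-4} \notag \\
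	&\geq p\,(n-2-p)\,R^{-p-2}+p\,(p+2)\,r^2\,R^{-p-4} \, ,
\end{align}
where we used that $|Px|^2\leq R^2-r^2$. In particular,
$G_k=(r_k^2+|x|^2)^{\frac{2-n}{2}}$ satisfies
\begin{align}	\label{e:G}
	-\Delta_P G_k\geq 0 \ \text{ everywhere and }\
	-\Delta_P G_k\geq c\,r_k^{-n} \ \text{ on } B_{r_k}(0) \, .
\end{align}
Set $g_0=G_0$ and, for $k\geq 1$,
\[
	g_k=G_k-G_{k-1}=\frac{n-2}{2}\int_{r_k^2}^{4\,r_k^2}(t+|x|^2)^{-\frac n2}\,dt \, .
\]
For $|x|\leq 2$ and all $k\geq 0$, these formulas give
\begin{align}
	c\,g_k\leq r_k^2\,(r_k+|x|)^{-n} &\leq C\,g_k \, ,	\label{e:g1} \\
	r_k\,|\nabla g_k|+r_k^2\,|\Hess g_k| &\leq C\,g_k \, .	\label{e:g2}
\end{align}

Let $\sigma$ be a finite measure on $B$, with total mass $|\sigma|$. Starting from
$\sigma_0=\sigma$, define functions $u_k,b_k,h_k$ on $B$ and measures
$\sigma_0\geq\sigma_1\geq\cdots$ inductively by
\begin{align}
	u_k&=g_k*\sigma_k \, , &
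	b_k&=2^{-\frac k2}+\sum_{j=0}^k 2^{\frac{j-k}{2}}\,u_j \, ,	\label{e:def1} \\
	h_k&=\frac{b_k}{M\,\min_{0\leq j\leq k}b_j} \, , &
	\sigma_{k+1}&=\left(1-\eta\,\min\{1,h_k\}\right)\sigma_k \, .	\label{e:def2}
\end{align}
The constant $\eta\in(0,1/2]$ is chosen below. One should think of $u_k$ as the
part of the potential at scale $r_k$, and of $b_k/r_k$ as a bound for the slope
coming from this scale and all larger ones. The measure that is left behind at
each step will make the potential strictly superharmonic.

The functions $u_k$ and $b_k$ are smooth and $h_k\geq 1/M$. For any choice of
$\eta$, \eqref{e:g2} gives
\begin{align}	\label{e:ub}
	r_k\,|\nabla u_k|+r_k^2\,|\Hess u_k|\leq C\,u_k \quad\text{and}\quad
	r_k\,|\nabla b_k|+r_k^2\,|\Hess b_k|\leq C\,b_k \, .
\end{align}
Integrating the bound for $\nabla\log b_j$ along segments gives $C_0=C_0(n)\geq 1$
so that
\begin{align}	\label{e:harnack}
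	h_j(y)\leq C_0\,h_j(x) \quad\text{if } x,y\in B,\ |x-y|\leq r_k
	\text{ and } j\leq k \, .
\end{align}
We now fix $\eta=1/(56\,C_0)$, which depends only on $n$.

\subsection{Depth of the wells}

The first lemma says that, wherever $\sigma$ is concentrated, the potential below
some scale is large compared to $b_k$ at that scale.

\begin{Lem}	\label{l:depth}
If $a\in B$ and $\limsup_{r\to0}r^{2-n-\epsilon}\,\sigma(B_r(a))>0$, then there
exists $k\geq 0$ with
\[
	\sum_{j>k}u_j(a)>M\,b_k(a) \, .
\]
\end{Lem}

\begin{proof}
Suppose that there is no such $k$. Evaluating all functions at $a$, set
\[
	S_k=\frac12\,b_k+\sum_{j>k}u_j \, ,
\]
so that $S_k\leq 2\,M\,b_k$. Since $b_{k+1}=2^{-1/2}\,b_k+u_{k+1}$, we have
\begin{align}	\label{e:drop}
	S_k-S_{k+1}=\frac{1-2^{-1/2}}{2}\,b_k+\frac12\,u_{k+1}\geq\frac{b_k}{7} \, .
\end{align}
In particular, $S_k\leq S_j\leq 2\,M\,b_j$ for each $j\leq k$, and so
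$h_k\,S_k\leq 2\,b_k$. Using this in \eqref{e:drop} gives
$S_{k+1}\leq(1-h_k/14)\,S_k$. If we set $H_k=\sum_{j<k}h_j(a)$, it follows that
\begin{align}	\label{e:gain}
	u_k(a)\leq b_k(a)\leq 2\,S_k\leq 2\,S_0\,e^{-H_k/14} \, .
\end{align}

We compare this with the amount of measure that has been left behind near $a$.
Since $1-t\geq e^{-2t}$ on $[0,1/2]$, \eqref{e:harnack} shows that the density of
$\sigma_k$ with respect to $\sigma$ on $B_{r_k}(a)$ is at least
$e^{-2\,\eta\,C_0\,H_k}=e^{-H_k/28}$. Thus, by \eqref{e:g1},
\begin{align}	\label{e:loss}
	u_k(a)\geq c\,r_k^{2-n}\,e^{-H_k/28}\,\sigma(B_{r_k}(a)) \, .
\end{align}
Since $H_k\geq k/M$, \eqref{e:gain} and \eqref{e:loss} give
\[
	r_k^{2-n-\epsilon}\,\sigma(B_{r_k}(a))\leq C\,S_0\,(2/e)^{\epsilon\,k}\to0 \, .
\]
Every $r<1$ is within a factor of two of some $r_k\geq r$, so this contradicts the
hypothesis.
\end{proof}

\subsection{Strict superharmonicity}

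Fix an integer $K\geq 1$. Define the potential $U$, its tails $T_k$, and
thresholds $\tau_k$ by
\begin{align}	\label{e:U}
	U=\sum_{j=0}^K u_j \, , \qquad T_k=\sum_{j=k+1}^K u_j \, , \qquad
	\tau_k=M\,b_k \, .
\end{align}
Empty sums are zero. We will also need
\begin{align}	\label{e:m}
	v_k(x)=r_k^{2-n}\,\sigma_k(B_{r_k}(x)) \quad\text{and}\quad
	m=\sum_{k=0}^K r_k^{-2}\,\min\{1,h_k\}\,v_k \, .
\end{align}
Note that $v_k\leq C\,u_k$ by \eqref{e:g1}. The next lemma gives bounds in the
other direction.

\begin{Lem}	\label{l:sums}
For each $l\geq 0$, we have on $B$ that
\begin{align}	\label{e:sums}
	\sum_{j=l}^K u_j\leq C\,u_l+C\sum_{k=l}^K v_k \quad\text{and}\quad
	\sum_{j=l}^K 2^j\,u_j\leq C\,2^l\,u_l+C\sum_{k=l}^K 2^k\,v_k \, .
\end{align}
\end{Lem}

\begin{proof}
Fix $j\geq l$ and apply \eqref{e:g1}. Outside $B_{r_l}(0)$, we have
$g_j\leq C\,4^{l-j}\,g_l$. On $B_{r_k}(0)\setminus B_{r_{k+1}}(0)$ with
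$l\leq k<j$, we have $g_j\leq C\,4^{k-j}\,r_k^{2-n}$. The same bound holds with
$k=j$ on $B_{r_j}(0)$. Since $\sigma_j\leq\sigma_k$ for $k\leq j$, we get
\[
	u_j\leq C\,4^{l-j}\,u_l+C\sum_{k=l}^j 4^{k-j}\,v_k \, .
\]
Summing over $j$, with weights $1$ and $2^j$, gives the two claims.
\end{proof}

We show next that $m$ is a lower bound for $-\Delta_P U$, up to a constant, and
that $m$ is large inside the wells. The factor $2^{-L/2}$ will let us absorb the
errors in Section \ref{s:cut}.

\begin{Lem}	\label{l:strict}
On $B$, we have for every $n$-plane $P$ that
\begin{align}	\label{e:strict1}
	-\Delta_P U\geq c\,m \quad\text{and}\quad
	|\nabla U|\leq C\,|\sigma|+C\,M\,m \, .
\end{align}
Moreover, there exists $L_0=L_0(n)$ so that if $L\geq L_0$, then at any point
where $T_i\geq\tau_i/4$
\begin{align}	\label{e:strict2}
	\frac{\tau_i}{r_i^2}+\frac{|\nabla T_i|}{r_i}\leq C\,2^{-\frac L2}\,m \, .
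\end{align}
\end{Lem}

\begin{proof}
Summation by parts gives
\[
	U=G_K*\sigma_K+\sum_{k<K}G_k*(\sigma_k-\sigma_{k+1}) \, .
\]
For each $k\leq K$, the measure paired with $G_k$ is at least
$\eta\,\min\{1,h_k\}\,\sigma_k$. Thus, the first bound in \eqref{e:strict1}
follows from \eqref{e:G} and \eqref{e:harnack}. The second follows from
\eqref{e:ub} and Lemma \ref{l:sums} with $l=0$, since $u_0\leq|\sigma|$ and
$h_k\geq 1/M$.

We turn to \eqref{e:strict2}. Work at a point where $T_i\geq\tau_i/4$ and set
\[
	l=i+L \quad\text{and}\quad J=\sum_{k=l}^K 2^{k-i}\,v_k \, .
\]
If $j\geq i$, then \eqref{e:g1} gives $g_j\leq C\,2^{(n-2)(j-i)}\,g_i$ and, thus,
$u_j\leq C\,2^{(n-2)(j-i)}\,b_i$. Since $M=2^{nL}$, the first $L$ scales below
$r_i$ contribute very little:
\begin{align}	\label{e:top}
	\sum_{j=i}^{l}2^{j-i}\,u_j\leq C\,2^{(n-1)L}\,b_i=C\,2^{-L}\,\tau_i \, .
\end{align}
Combining \eqref{e:top} with Lemma \ref{l:sums} and \eqref{e:ub} gives
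\[
	\frac{\tau_i}{4}\leq T_i\leq C\,2^{-L}\,(\tau_i+J) \quad\text{and}\quad
	r_i\,|\nabla T_i|\leq C\,(\tau_i+J) \, .
\]
Therefore, once $L$ is large depending only on $n$,
\begin{align}	\label{e:J}
	\tau_i\leq C\,2^{-L}\,J \quad\text{and}\quad r_i\,|\nabla T_i|\leq C\,J \, .
\end{align}

It remains to bound $J$ in terms of $m$. Call an index $k$ with $l\leq k\leq K$
\emph{light} if
\[
	k-i<(n+1)\,L \quad\text{and}\quad 2^{k-i}\,v_k<2^{\frac L2}\,\tau_i \, .
\]
There are at most $n\,L$ light indices. By \eqref{e:J}, they contribute at most
$C\,L\,2^{-L/2}\,J$ to $J$, and this is at most $J/2$ for $L$ large.

For $k\geq i$, the definition of $h_k$ gives the two lower bounds
\[
	h_k\geq 2^{-nL} \quad\text{and}\quad
	h_k\geq\frac{u_k}{\tau_i}\geq c\,\frac{v_k}{\tau_i} \, .
\]
If $l\leq k\leq K$ and $k$ is not light, then one of these gives
$2^{k-i}\,h_k\geq c\,2^{L/2}$. Since also $2^{k-i}\geq 2^L$, we get
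$2^{k-i}\min\{1,h_k\}\geq c\,2^{L/2}$. Keeping only these indices gives
\[
	r_i^2\,m\geq\sum_{k=l}^K\left(2^{k-i}\min\{1,h_k\}\right)
	\left(2^{k-i}\,v_k\right)\geq c\,2^{\frac L2}\,J \, .
\]
Together with \eqref{e:J}, this gives \eqref{e:strict2}.
\end{proof}

\section{Cutting out the singular set}	\label{s:cut}

We will now show that a vector field can be modified to vanish near a small set
with an arbitrarily small loss of divergence. The estimate is pointwise and holds
on all $n$-planes at once, so it can be integrated against a varifold of unknown
volume.

\begin{Thm}	\label{t:cut}
There exist $\epsilon\in(0,1)$ and $\Lambda_0\in(0,1/8]$, depending only on $n$,
so that the following holds. Suppose that
\begin{itemize}
\item $E\subset B$ is compact and $\cH^{n-2+\epsilon}(E)=0$,
\item $\phi$ is smooth on $B$ and negative on $\partial B$,
\item $Y$ is a smooth vector field with compact support in $\{\phi>0\}$,
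\end{itemize}
and set $W=\nabla\phi+Y$. Then there are numbers $\kappa_\nu\to0$, smooth functions
$0\leq\chi_\nu\leq1$ and smooth vector fields $X_\nu$, with $\chi_\nu$ and $X_\nu$
compactly supported in $\{\phi>0\}\setminus E$, so that $\chi_\nu\to1$ pointwise on
$\{\phi>0\}\setminus E$ and
\begin{align}	\label{e:cut}
	\dv_P X_\nu-\Lambda\,|X_\nu|\geq
	\chi_\nu\left(\dv_P W-\Lambda\,|W|-\kappa_\nu\right)
\end{align}
on $B$ for every $n$-plane $P$ and every $\Lambda\in[0,\Lambda_0]$.
\end{Thm}

Multiplying $\phi$ and $Y$ by the same positive constant, we can assume throughout
this section that $|\nabla\phi|$, $|\Hess\phi|$, $|Y|$ and $|\nabla Y|$ are at most
one. For now, $L\geq L_0$, $\sigma$ and $K$ are arbitrary. With $U$, $T_k$ and
$\tau_k$ as in \eqref{e:U}, set
\[
	w=\phi-U \, .
\]
We will repeatedly use the following consequences of \eqref{e:def1}:
\begin{align}	\label{e:tau}
	1\leq\frac{\tau_k}{r_k}\leq 2^{-\frac12}\,\frac{\tau_{k+1}}{r_{k+1}}
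	\quad\text{and}\quad
	\sum_{j\leq k}\frac{u_j}{r_j}\leq\frac{\tau_k}{r_k} \, .
\end{align}

\subsection{A level that varies}

For $0\leq k\leq K$, define
\begin{align}	\label{e:a}
	a_k=\phi-\sum_{j\leq k}u_j-\tau_k \, , \quad\text{so that}\quad
	w-a_k=\tau_k-T_k \, .
\end{align}
Thus $w$ lies below the level $a_k$ exactly where $T_k>\tau_k$. By \eqref{e:ub} and
\eqref{e:tau},
\begin{align}	\label{e:abound}
	r_k\left(|\nabla a_k|+|\nabla\tau_k|\right)
	+r_k^2\left(|\Hess a_k|+|\Hess\tau_k|\right)\leq C\,\tau_k \, .
\end{align}

We combine the levels $0,a_0,\dots,a_K$ with a regularized maximum; cf.
\cite[Chapter I]{D}. Fix a smooth convex function $\psi$ with
$\psi(t)=\max\{t,0\}$ for $|t|\geq1/8$. Then $0\leq\psi'\leq1$ and
$0\leq\psi(t)-\max\{t,0\}\leq1/8$. Set $\ell_{-1}=0$ and
\[
	\ell_k=\ell_{k-1}+\tau_k\,\psi\left(\frac{a_k-\ell_{k-1}}{\tau_k}\right) .
\]
By \eqref{e:a}, the functions $F_k=w-\ell_k$ satisfy $F_{-1}=w$ and
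\begin{gather}
	F_k\leq\min\{F_{k-1},\,\tau_k-T_k\}\leq F_k+\frac{\tau_k}{8} \, ,	\label{e:F1} \\
	\ell_k=\ell_{k-1} \ \text{ on the open set }\
	\Big\{F_{k-1}<\tau_k-T_k-\frac{\tau_k}{8}\Big\} \, .	\label{e:F2}
\end{gather}
The next lemma shows that $\ell_k$ obeys the same derivative bounds as $a_k$.

\begin{Lem}	\label{l:level}
We have $r_k\,|\nabla\ell_k|+r_k^2\,|\Hess\ell_k|\leq C\,\tau_k$ for
$0\leq k\leq K$.
\end{Lem}

\begin{proof}
Set $t=(a_k-\ell_{k-1})/\tau_k$ and evaluate $\psi$ and its derivatives at $t$. The
chain rule gives
\begin{align*}
	\nabla\ell_k&=(1-\psi')\,\nabla\ell_{k-1}+\psi'\,\nabla a_k
	+(\psi-t\,\psi')\,\nabla\tau_k \, , \\
	\Hess\ell_k&=(1-\psi')\Hess\ell_{k-1}+\psi'\Hess a_k
	+(\psi-t\,\psi')\Hess\tau_k+\tau_k\,\psi''\,\nabla t\otimes\nabla t \, .
\end{align*}
Both $\psi-t\,\psi'$ and $\psi''$ are bounded and vanish for $|t|\geq1/8$. The first
line and \eqref{e:abound} give
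$|\nabla\ell_k|\leq|\nabla\ell_{k-1}|+C\,\tau_k/r_k$. These increments grow
geometrically by \eqref{e:tau}, so adding them up gives the gradient bound.

It follows that $|\nabla t|\leq C/r_k$ where $|t|\leq1/8$. The second line now gives
$|\Hess\ell_k|\leq|\Hess\ell_{k-1}|+C\,\tau_k/r_k^2$, and we add up as before.
\end{proof}

\subsection{Turning the vector field}

Fix a smooth nondecreasing function $\zeta$ that is zero on $(-\infty,1/4]$ and one
on $[1/2,\infty)$, and set $\zeta_k=\zeta(T_k/\tau_k)$. Define vector fields by
$Z_{-1}=-Y$,
\begin{align}	\label{e:Z}
	Z_k=(1-\zeta_k)\,Z_{k-1}+\zeta_k\,\nabla\ell_k \, , \quad\text{and}\quad
	X=\nabla w-Z_K \, .
\end{align}
The field $X$ is $\nabla w+Y$ away from the wells. We show first that the
corrections inside the wells are small compared to $m$.

\begin{Lem}	\label{l:error}
On $B$, we have for every $n$-plane $P$ that
\[
	|Z_K+Y|+|\dv_P(Z_K+Y)|\leq C\,2^{-\frac L2}\,m \, .
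\]
\end{Lem}

\begin{proof}
Fix $x\in B$. If $T_k(x)<\tau_k(x)/4$ for every $k\leq K$, then $Z_K=-Y$ near $x$ and
we are done. Otherwise, let $i$ be the largest index with $T_i(x)\geq\tau_i(x)/4$,
so that $Z_K=Z_i$ near $x$. Set
\[
	e_k=\frac{\tau_k}{r_k^2}+\frac{|\nabla T_k|}{r_k} \, .
\]
Each $Z_k$ is a convex combination of $-Y,\nabla\ell_0,\dots,\nabla\ell_k$, so Lemma
\ref{l:level} and \eqref{e:tau} give $|Z_k|+|Z_{k-1}|\leq C\,\tau_k/r_k$. Since
$T_k\leq\tau_k/2$ wherever $\nabla\zeta_k\neq0$, \eqref{e:abound} gives
\[
	|\nabla\zeta_k|\leq C\left(\frac{|\nabla T_k|}{\tau_k}+\frac{1}{r_k}\right) .
\]
Taking the divergence of \eqref{e:Z} and using Lemma \ref{l:level} again, we get
\begin{align}	\label{e:step}
	|\dv_P Z_k|&\leq|\dv_P Z_{k-1}|+|\Delta_P\ell_k|
	+|\nabla\zeta_k|\,|\nabla\ell_k-Z_{k-1}| \notag \\
	&\leq|\dv_P Z_{k-1}|+C\,e_k \, .
\end{align}
If $k\leq i$, then \eqref{e:ub} and \eqref{e:tau} give
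$|\nabla T_k|\leq|\nabla T_i|+C\,\tau_i/r_i$ and, thus, $e_k\leq C\,2^{k-i}\,e_i$. We
can therefore sum \eqref{e:step} over $k\leq i$. Since $e_i\geq\tau_i/r_i\geq1$ also
bounds the terms coming from $Y$, we conclude at $x$ that
\[
	|Z_K+Y|+|\dv_P(Z_K+Y)|\leq C\,e_i \, .
\]
The lemma follows from this and \eqref{e:strict2}.
\end{proof}

The next lemma will show that $X$ is normal to the cut.

\begin{Lem}	\label{l:normal}
Suppose that $0<\delta\leq2^{-K/2}/8$ and $F_K(x)\leq\delta$.
\begin{enumerate}
\item If $T_k(x)\geq\tau_k(x)/2$ for some $k\leq K$, then $X(x)=\nabla F_K(x)$.
\item Otherwise, $w(x)\leq\delta$ and $X(x)-\nabla F_K(x)$ is a multiple of $Y(x)$.
\end{enumerate}
\end{Lem}

\begin{proof}
Set $D_k=\nabla\ell_k-Z_k$, so that $D_K=X-\nabla F_K$ and $D_{-1}=Y$. By
\eqref{e:Z},
\[
	D_k=(1-\zeta_k)\,(\nabla\ell_k-Z_{k-1}) \, .
\]
In particular, $D_k=0$ wherever $T_k\geq\tau_k/2$.

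Suppose instead that $T_k<\tau_k/2$ and $F_k\leq\delta$ at $x$. Since
$\delta\leq\tau_k/8$, \eqref{e:F1} gives $\min\{F_{k-1},\tau_k-T_k\}\leq\tau_k/4$. As
$\tau_k-T_k>\tau_k/2$, we must have $F_{k-1}\leq\tau_k/4$. Thus \eqref{e:F2} gives
$\ell_k=\ell_{k-1}$ near $x$, and we have at $x$ that
\[
	F_{k-1}=F_k\leq\delta \quad\text{and}\quad D_k=(1-\zeta_k)\,D_{k-1} \, .
\]
Start at $k=K$ and repeat this. In case (1), we stop at an index where $D_k=0$. In
case (2), we continue down to $F_{-1}=w$ and $D_{-1}=Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cut}]
We first fix the constants. Since $X=W-\nabla U-(Z_K+Y)$, Lemmas \ref{l:strict} and
\ref{l:error} give
\begin{align*}
	\dv_P X&\geq\dv_P W+\big(c-C\,2^{-\frac L2}\big)\,m \, , \\
	|X-W|&\leq C\,|\sigma|+C\,M\,m \, .
\end{align*}
Fix $L\geq L_0$ so that $C\,2^{-L/2}\leq c/2$. This determines $M$ and $\epsilon$ by
\eqref{e:M}. Next, fix $\Lambda_0\in(0,1/8]$ so that $\Lambda_0\,C\,M\leq c/2$. All of
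these depend only on $n$. For any $\sigma$, any $K$, and $0\leq\Lambda\leq\Lambda_0$,
we now have
\begin{align}	\label{e:X}
	\dv_P X-\Lambda\,|X|\geq\dv_P W-\Lambda\,|W|-C\,|\sigma| \, .
\end{align}

\vskip2mm
\noindent
{\bf The measure}.
Set $d=n-2+\epsilon$. For each $i\geq1$, cover $E$ by finitely many balls
$B_{\rho_{ij}}(x_{ij})$ with $x_{ij}\in E$ and $\sum_j\rho_{ij}^d\leq2^{-i}$. Given
$t>0$, let $\sigma$ be the sum of the point masses of weight $t\,\rho_{ij}^d$ at the
points $x_{ij}$. Then $\sigma$ is supported in $E$ and $|\sigma|\leq t$. If
$a\in B_{\rho_{ij}}(x_{ij})$, then $\sigma(B_{\rho_{ij}}(a))\geq t\,\rho_{ij}^d$. Hence
Lemma \ref{l:depth} applies at every $a\in E$, so the sets
\[
	\bigcup_{k<K}\Big\{\sum_{j=k+1}^K u_j>\tau_k\Big\} \, , \qquad K=1,2,\dots,
\]
cover $E$. They are open in $B$ and increase with $K$, so one of them contains $E$.
Fix this $K$. By \eqref{e:F1}, we have $F_K<0$ on $E$ and $F_K\leq w\leq\phi$ on $B$.
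Set
\[
	\delta=\min\{t,\,2^{-K/2}/8\} \quad\text{and}\quad \chi=\zeta(F_K/\delta) \, .
\]
The function $\chi$ has compact support in $\{\phi>0\}\setminus E$.

\vskip2mm
\noindent
{\bf The term from the cutoff}.
We claim that $X=\nabla F_K$ on $\{F_K\leq\delta\}$ when $t$ is small. By Lemma
\ref{l:normal}, it is enough to show that case (2) of that lemma does not occur on
$\spt Y$. At a point where it occurs, we have for every $k\geq0$ that
\begin{align}	\label{e:low}
	\phi=w+U\leq\delta+\sum_{j\leq k}u_j+\frac{\tau_k}{2}
	\leq C\,M\,2^{(n-2)k}\,t+M\,2^{-\frac k2} \, ,
\end{align}
where we used that $u_j\leq C\,r_j^{2-n}\,t$. Choosing first $k$ large and then $t$
small makes the right-hand side less than the minimum of $\phi$ on $\spt Y$. This
proves the claim. It follows that
\[
	\dv_P(\chi\,X)=\chi\,\dv_P X
	+\frac{\zeta'(F_K/\delta)}{\delta}\,|\nabla^P F_K|^2\geq\chi\,\dv_P X \, .
\]
Combining this with \eqref{e:X}, we see that $\chi$ and $\chi\,X$ satisfy
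\eqref{e:cut} with error $\kappa=C\,t$.

\vskip2mm
\noindent
{\bf The cutoff tends to one}.
Fix $x\notin E$ with $\phi(x)>0$. By \eqref{e:g1}, we have for every $j$ that
\[
	u_j(x)\leq C\,t\,4^{-j}\dist(x,E)^{-n} \, .
\]
Since $\tau_k\geq2^{-k/2}$, it follows for all small $t$ that $w(x)>t\geq\delta$ and
$T_k(x)<\tau_k(x)/2$ for every $k$. Neither case of Lemma \ref{l:normal} is then
possible. Thus $F_K(x)>\delta$ and $\chi(x)=1$. The theorem follows by taking a
sequence $t\to0$.
\end{proof}

\section{Volume bounds and extension}	\label{s:ext}

We will apply Theorem \ref{t:cut} twice, first to bound the volume and then to
compute the first variation. The volume bound needs a bump function that is
strictly subharmonic near the singular set. This is what allows $A$ to be
noncompact.

\begin{Lem}	\label{l:bump}
If $E\subset B$ is compact and $\cH^{n-\frac12}(E)=0$, then there are a smooth
function $\phi$ on $B$ and an open set $D\supset E$ so that $\phi(0)>0$, $\phi<0$ on
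$\partial B$, and
\begin{align}	\label{e:bump}
	\Delta_P\phi-\frac18\,|\nabla\phi|\geq2 \quad\text{on } D\cap B
	\text{ for every $n$-plane } P \, .
\end{align}
\end{Lem}

\begin{proof}
Set $p=n-\frac52>0$ and $x_0=0$, and let $\rho_0>0$ be small. Cover
$E\setminus B_{\rho_0}(0)$ by finitely many balls $B_{\rho_j}(x_j)$, $j\geq1$, that
are centered in this set and satisfy $\sum_{j\geq1}\rho_j^{p+2}\leq\rho_0^{p+2}$. Let
$D$ be the union of the $B_{\rho_j}(x_j)$ for $j\geq0$. With
$R_j^2=\rho_j^2+|x-x_j|^2$ and $\beta>0$, define
\[
	\phi=\frac12-|x|^2-\beta\sum_{j\geq0}\rho_j^{p+2}\,R_j^{-p} \, .
\]
This is negative on $\partial B$. On $B$, \eqref{e:R} gives
$-\Delta_P R_j^{-p}\geq\frac p2\,R_j^{-p-2}$, while
$|\nabla R_j^{-p}|\leq2\,p\,R_j^{-p-2}$. Therefore
\[
	\Delta_P\phi-\frac18\,|\nabla\phi|\geq-2n-1
	+\frac{\beta\,p}{4}\sum_{j\geq0}\left(\frac{\rho_j}{R_j}\right)^{p+2} .
\]
At each point of $D$, there is a $j$ with $R_j^2\leq2\,\rho_j^2$. Thus \eqref{e:bump}
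holds for some $\beta=\beta(n)$. Finally, since $|x_j|\geq\rho_0$ for $j\geq1$, we have
$\phi(0)\geq\frac12-2\,\beta\,\rho_0^2$. This is positive for $\rho_0$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main} for $n\geq3$]
Let $\epsilon$ and $\Lambda_0$ be given by Theorem \ref{t:cut}. By a finite covering
for (1) and a partition of unity for (2), it suffices to work near each point of
$A$. After a translation and a dilation, the point is $0$, $B\subset O$, and
$\Lambda\leq\Lambda_0$. Set $E=A\cap B$.

Given $\phi$ and $Y$ as in Theorem \ref{t:cut}, the fields $X_\nu$ have compact
support in $O\setminus A$. Hence \eqref{e:H} and \eqref{e:cut} give
\begin{align}	\label{e:test}
	\int\chi_\nu\left(\dv_P W-\Lambda\,|W|-\kappa_\nu\right)dV\leq0 \, .
\end{align}

\vskip2mm
\noindent
{\bf The volume bound}.
Take $\phi$ and $D$ from Lemma \ref{l:bump} and take $Y=0$. Once $|\kappa_\nu|\leq1$,
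the expression in parentheses in \eqref{e:test} is at least one on $D\cap B$. It is
at least $-C_\phi$ on all of $B$, for a constant $C_\phi>0$ that depends only on
$\phi$ and $n$. Thus
\[
	\int_D\chi_\nu\,d\|V\|\leq C_\phi\,\|V\|(B\setminus D) \, .
\]
The set $B\setminus D$ is a compact subset of $O\setminus A$. Fatou's lemma gives
\[
	\|V\|\left(\{\phi>0\}\setminus A\right)\leq(1+C_\phi)\,\|V\|(B\setminus D)<\infty \, .
\]
Since $\{\phi>0\}$ is a neighborhood of $0$, and neither $\phi$ nor $D$ depends on
$V$, this proves (1).

\vskip2mm
\noindent
{\bf The first variation}.
By (1), we now know that $\|V\|(B\setminus A)<\infty$. Take $\phi=\frac12-|x|^2$. Let
$Y$ be any smooth vector field with compact support in $B_{1/2}(0)$, and apply
\eqref{e:test} with $W=\nabla\phi+\lambda\,Y$ for $\lambda>0$. Dominated convergence
gives
\[
	\int_{\{\phi>0\}\setminus A}\left(\Delta_P\phi+\lambda\,\dv_P Y
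	-\Lambda\,|\nabla\phi+\lambda\,Y|\right)dV\leq0 \, .
\]
Dividing by $\lambda$ and letting $\lambda\to\infty$ gives \eqref{e:H} for $Y$. This
proves (2).
\end{proof}

\section{Surfaces and other consequences}	\label{s:last}

\subsection{Surfaces}

The Green's function is logarithmic when $n=2$. Rather than repeat the
construction, we take a product with a line.

\begin{proof}[Proof of Theorem \ref{t:main} for $n=2$]
Let $\epsilon$ be the constant for $n=3$ and suppose that $\cH^{\epsilon}(A)=0$. The
product of a ball of radius $\rho<1$ with a unit interval is covered by at most
$3/\rho$ balls of radius $2\,\rho$. Therefore $\cH^{1+\epsilon}(A\times\RR)=0$.

The $3$-varifold $V\times\RR$ has mean curvature at most $\Lambda$ in
$(O\setminus A)\times\RR$, so the theorem applies to it. Applying (1) to
$Q\times[0,1]$ and projecting the resulting compact set to $O\setminus A$ gives (1)
for $V$. Applying (2) to the fields $\xi(t)\,Y(x)$, where $\xi\geq0$ is a bump
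function on $\RR$ and $Y$ has compact support in $O$, gives (2) for $V$.
\end{proof}

Theorem \ref{t:two} is the case $\Lambda=0$, since a set of Hausdorff dimension at
most $n-2$ satisfies \eqref{e:small}.

\subsection{Riemannian manifolds}

\begin{proof}[Proof of Corollary \ref{c:riem}]
The statement is local. By Nash's theorem, \cite{Na}, we can assume that the
manifold is a relatively closed submanifold $\mathcal M$ of an open set
$O\subset\RR^N$, with bounded second fundamental form. A varifold that is
stationary in $\mathcal M\setminus A$ then satisfies
\begin{align}	\label{e:Hvec}
	\int\dv_P X\,dV=-\int\langle X,\mathbf H\rangle\,d\|V\|
\end{align}
for $X$ with compact support in $O\setminus A$, where $\mathbf H$ is bounded and
normal to $\mathcal M$.

Theorem \ref{t:main} and the Riesz representation theorem give \eqref{e:Hvec} for
all $X$ with compact support in $O$, with some bounded field in place of
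$\mathbf H$. The two fields agree $\|V\|$-almost everywhere, since $\|V\|(A)=0$. Thus
the right-hand side of \eqref{e:Hvec} vanishes whenever $X$ is tangent to
$\mathcal M$.
\end{proof}

\subsection{Smooth submanifolds}

\begin{proof}[Proof of Corollary \ref{c:smooth}]
By Theorem \ref{t:main}, $\Sigma$ is a stationary varifold in $O$. The first claim is
then the monotonicity formula; see \cite[Section 17]{Si2}.

Suppose that $\Sigma$ is oriented, and let $\omega$ be a smooth $(n-1)$-form with
compact support in $O$. Monotonicity gives $\Vol(B_r(x)\cap\Sigma)\leq C'\,r^n$ for
$x\in\spt\omega$ and all small $r$. Since $\cH^{n-1}(A)=0$, we can cover
$A\cap\spt\omega$ by finitely many balls $B_{\rho_j}(x_j)$, centered in this set, with
$\sum\rho_j^{n-1}$ as small as we like.

Let $\chi$ be the product of smooth cutoffs $0\leq\chi_j\leq1$, where $\chi_j$ vanishes
on $B_{\rho_j}(x_j)$, equals one off $B_{2\rho_j}(x_j)$, and has
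$|\nabla\chi_j|\leq2/\rho_j$. Then
\[
	\int_\Sigma\left(1-\chi+|\nabla\chi|\right)\leq C''\sum_j\rho_j^{n-1} \, .
\]
By properness, $\chi\,\omega$ has compact support on $\Sigma$, so Stokes' theorem gives
$\int_\Sigma d(\chi\,\omega)=0$. Letting $\sum\rho_j^{n-1}\to0$ gives
$\int_\Sigma d\omega=0$.
\end{proof}

\begin{thebibliography}{HL2}

\bibitem[Al]{Al}
W.K. Allard, \emph{On the first variation of a varifold},
Ann. of Math. (2) 95 (1972), 417--491.

\bibitem[Am]{Am}
F.J. Almgren, Jr., \emph{Almgren's big regularity paper},
World Scientific Monograph Series in Mathematics 1, World Scientific, 2000.

\bibitem[Be]{Be}
L. Bers, \emph{Isolated singularities of minimal surfaces},
Ann. of Math. (2) 53 (1951), 364--386.

\bibitem[CM]{CM}
T.H. Colding and W.P. Minicozzi II, \emph{Minimal submanifolds confined in space},
preprint, arXiv:2605.15031.

\bibitem[DS]{DS}
E. De Giorgi and G. Stampacchia,
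\emph{Sulle singolarit\`a eliminabili delle ipersuperficie minimali},
Atti Accad. Naz. Lincei Rend. Cl. Sci. Fis. Mat. Nat. (8) 38 (1965), 352--357.

\bibitem[D]{D}
J.-P. Demailly, \emph{Complex analytic and differential geometry},
online book, Institut Fourier, Grenoble.

\bibitem[G]{G}
R. Gulliver,
\emph{Removability of singular points on surfaces of bounded mean curvature},
J. Differential Geom. 11 (1976), 345--350.

\bibitem[HL1]{HL1}
R. Harvey and H.B. Lawson, Jr., \emph{Extending minimal varieties},
Invent. Math. 28 (1975), 209--226.

\bibitem[HL2]{HL2}
F.R. Harvey and H.B. Lawson, Jr.,
\emph{Removable singularities for nonlinear subequations},
Indiana Univ. Math. J. 63 (2014), 1525--1552.

\bibitem[Ma]{Ma}
P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces},
Cambridge Studies in Advanced Mathematics 44, Cambridge University Press, 1995.

\bibitem[Na]{Na}
J. Nash, \emph{The imbedding problem for Riemannian manifolds},
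Ann. of Math. (2) 63 (1956), 20--63.

\bibitem[Ni]{Ni}
J.C.C. Nitsche, \emph{On new results in the theory of minimal surfaces},
Bull. Amer. Math. Soc. 71 (1965), 195--270.

\bibitem[RS]{RS}
R. Remmert and K. Stein,
\emph{\"Uber die wesentlichen Singularit\"aten analytischer Mengen},
Math. Ann. 126 (1953), 263--306.

\bibitem[Sh]{Sh}
B. Shiffman, \emph{On the removal of singularities of analytic sets},
Michigan Math. J. 15 (1968), 111--120.

\bibitem[Si1]{Si1}
L. Simon, \emph{On a theorem of de Giorgi and Stampacchia},
Math. Z. 155 (1977), 199--204.

\bibitem[Si2]{Si2}
L. Simon, \emph{Lectures on geometric measure theory},
Proc. Centre Math. Anal. Austral. Nat. Univ. 3, 1983.

\bibitem[W]{W}
B. White,
\emph{Controlling area blow-up in minimal or bounded mean curvature varieties},
J. Differential Geom. 102 (2016), 501--535.

\end{thebibliography}

\end{document}
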